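\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Zp}{\mathbf Z_p}
\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\Fp}{\mathbf F_p}
\newcommand{\Ga}{\mathbf G_a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bT}{\mathbb T}
\newcommand{\D}{\mathbf D}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\m}{\mathfrak m}
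\newcommand{\BC}{\mathcal{BC}}
\newcommand{\LC}{\mathcal{LC}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\Frac}{\mathrm{Frac}}

\begin{document}

\title[Locally compact sheaves and Frobenius modules]{Locally compact sheaves of $\Zp$-modules and Frobenius modules over $A_{\inf}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Le Bras classified Banach--Colmez spaces, the sheaves on perfectoid spaces built in finitely many steps from $\Qp$ and $\Ga$, by complexes of coherent sheaves on the Fargues--Fontaine curve. We extend the classification to integral coefficients and drop the assumption on how the sheaves are built. All proper $v$-sheaves of $\Zp$-modules, of any dimension and over any base, are classified by torsion almost Frobenius modules over $A_{\inf}$. All locally compact ones are classified by projective systems of such modules. Le Bras's equivalence is recovered on the generic fibre. The main steps are analogues for $v$-sheaves of the theorems of Peter--Weyl and of van Dantzig.
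\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Banach--Colmez spaces first appeared as a tool in $p$-adic Hodge theory \cite{Col}. They have since become basic objects in the geometrization of the local Langlands correspondence \cite{FS} and in the study of $p$-adic pro-\'etale cohomology \cite{ALM}.

Let $C$ be a complete algebraically closed extension of $\Qp$. Following Le Bras \cite{LB}, the category $\BC$ consists of the sheaves of $\Qp$-vector spaces on perfectoid spaces over $C$ that are obtained from $\Qp$ and $\Ga$ by kernels, cokernels and extensions. His main theorem \cite[Th.~1.2]{LB} describes it by means of the Fargues--Fontaine curve \cite{FF}
\[ X=\mathcal Y/\varphi^{\Z},\qquad \mathcal Y=\Spa(A_{\inf},A_{\inf})\setminus V(p[p^\flat]),\qquad A_{\inf}=W(\cO_{C^\flat}). \]
Let $\Coh_X^-\subset D^b(\Coh_X)$ be the category of complexes with $H^{-1}$ of slopes $<0$, with $H^0$ of slopes $\geq0$, and with no other cohomology. The theorem says that relative cohomology is an equivalence $R^0\tau_*:\Coh_X^-\simeq\BC$.

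Ansch\"utz and Le Bras \cite[\S3]{AL} later proved that $R\tau_*$ is fully faithful on perfect complexes over any base, and Colmez and Nizio\l{} \cite{CN} gave a condensed version of their result. With integral coefficients, analytic $p$-divisible groups have been classified by Fargues \cite{Fa} and Gerth \cite{Ge}. Sheaves of \'etale nature embed into Frobenius modules by the Riemann--Hilbert correspondences of Mann \cite[\S3.9]{Man} and Ansch\"utz--Le Bras--Mann \cite{ALM}. In all these results, the sheaves are assembled from pieces prescribed in advance.

There are many more commutative groups in perfectoid geometry: lattices in Banach--Colmez spaces and their reductions modulo $p$, Witt vectors of the tilted structure sheaf, the period sheaf $\bA_{\inf}$, and the closed subgroups and quotients of all these. Le Bras asks in \cite[\S1.1]{LB} for an explanation of the resemblance between $\BC$ and Serre's commutative unipotent proalgebraic groups \cite{Ser}. Serre's groups can be defined by geometric conditions alone, and Dieudonn\'e theory classifies them by torsion modules over $W(k)[\varphi^{\pm1}]$. We show that a classification of the same kind exists in perfectoid geometry, and that the equivalence $\Coh_X^-\simeq\BC$ is obtained from it by passing to the generic fibre.

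\subsection{Main results and plan of the paper}
Let $R$ be a perfectoid Tate ring of characteristic $p$, with pseudo-uniformizer $\varpi$, such that $\Spa(R,R^\circ)$ is strictly totally disconnected. The main case is $R=C^\flat$. Section~\ref{s:lc} introduces the following category.

\begin{definition}\label{d:lc}
A $v$-sheaf $Y$ over $\Spa(R,R^\circ)$ is \emph{compact} if it is proper. Its Berkovich space $|Y|$ is then compact Hausdorff. A $v$-sheaf $Y$ is \emph{locally compact} if it is a filtered union of compact subsheaves $Y_i$, and each point of $|Y|=\varinjlim|Y_i|$ has some $|Y_i|$ as a neighbourhood. We write $\LC$ for the category of locally compact sheaves of $\underline{\Zp}$-modules, and $\LC^c$ for the subcategory of compact ones.
\end{definition}

We impose no representability, smoothness, flatness or finiteness of dimension. The category $\LC$ contains $\BC$, and more generally every $\Zp$-module in partially proper locally spatial diamonds.

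Put $A=W(R^\circ)$ and $\m=\bigcup_n[\varpi^{1/p^n}]A$. Let $A_\varphi=A[\varphi^{\pm1}]$ be the ring of twisted Laurent polynomials, in which $\varphi a=\varphi(a)\varphi$. An $A$-module is \emph{torsion} if each element is killed by a power of the ideal $(p,[\varpi])$.

\begin{definition}\label{d:dm}
A \emph{Dieudonn\'e module} is a torsion left $A_\varphi$-module $M$ such that $\m\otimes_AM\to M$ is bijective. These form an abelian category $\DM$. A directed projective system $(M_i)$ in $\DM$ is \emph{locally finite} if its transition maps are surjective and if for every $i$ there is $j\geq i$ with the following property: for all $l\geq j$, $\ker(M_l\to M_j)$ is contained in a finitely generated $A_\varphi$-submodule of $\ker(M_l\to M_i)$.
\end{definition}

Thus $\DM$ is the category of torsion almost modules on $\mathrm{Spf}(A)/\varphi^{\Z}$. The role of the circle group is played by the sheaf of $A_\varphi$-modules
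\[ \bT=\bA\big[\tfrac1{p[\varpi]}\big]\Big/\Big(\bA\big[\tfrac1p\big]+\bA\big[\tfrac1{[\varpi]}\big]\Big),\qquad\text{where }\bA=W(\cO^\circ). \]
For $G\in\LC^c$ and an $A_\varphi$-module $M$, put
\[ \D(G)=\m\otimes_A\Hom(G,\bT),\qquad \Sol(M)=\cHom_{A_\varphi}(M,\bT). \]
Our main result is proved in Sections~\ref{s:dual} and~\ref{s:loc}.

\begin{theorem}\label{t:main}
\begin{enumerate}
\item[(i)] The functors $\D$ and $\Sol$ are quasi-inverse anti-equivalences between the abelian categories $\LC^c$ and $\DM$. Moreover $\Ext^i(G,H)=\Ext^i_{A_\varphi}(\D(H),\D(G))$ for all $G,H\in\LC^c$ and all $i$.
\item[(ii)] Every $G\in\LC$ is the filtered union of its compact subgroups $H$. The functor $G\mapsto(\D(H))_H$ is an anti-equivalence between $\LC$ and the full subcategory of $\mathrm{Pro}(\DM)$ formed by the locally finite systems.
\item[(iii)] These equivalences commute with base change. Consequently, proper sheaves of $\Zp$-modules over any small $v$-stack $\mathcal S$ are anti-equivalent to compatible families of Dieudonn\'e modules on the strictly totally disconnected spaces over $\mathcal S$.
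\end{enumerate}
\end{theorem}

In particular, every proper sheaf of $\Zp$-modules over $R$ is cut out, in a product of sheaves $\bA/(p^n,[\varpi]^n)$, by linear equations with coefficients in $A[\varphi^{\pm1}]$.

A Dieudonn\'e module has a generic fibre on $\mathcal Y$, obtained by completing and then inverting $p$. In Section~\ref{s:curve} we prove that this operation inverts Le Bras's functor, and we deduce his theorem.

\begin{theorem}\label{t:curve}
Let $R=C^\flat$ and $\cF\in\Coh_X^-$. Then $R^0\tau_*\cF=\Lambda[1/p]$ for some $\Lambda\in\LC^c$. For any such $\Lambda$, the generic fibre of $\D(\Lambda)$ is the derived dual $\cF^\vee$.
\end{theorem}

The difficulty in Theorem~\ref{t:main} is to produce even one nonzero homomorphism $G\to\bT$ from the mere properness of $G$. For classical compact groups this is done with Haar measure. Here it comes from the following structure theorem, proved in Section~\ref{s:generic}. Call a non-archimedean field \emph{maximal} if it is algebraically closed and spherically complete, with value group $\mathbf R_{>0}$. Every non-archimedean field has a maximal extension.

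\begin{theorem}\label{t:pw}
Suppose that $R$ is a maximal field. Every nonzero $G\in\LC^c$ has a quotient isomorphic to $\Fp$, or to $\cO^\circ/\pi$ for some pseudo-uniformizer $\pi\in R$.
\end{theorem}

In Section~\ref{s:ext} we deduce that $\Ext^i(G,\bT)$ is almost zero for all $G\in\LC^c$ and all $i>0$.

\begin{remark}
The reduction of extension groups to cohomology by a functorial resolution is the method of \cite{LB}. The case $G=\cO^\circ$ is due to Ansch\"utz--Le Bras \cite[\S3]{AL}, who derive it from a theorem of Breen \cite{Br}; see also \cite{Mat} for Frobenius modules on the perfect site.

The ideas behind Theorem~\ref{t:pw} come from stable group theory, although we use no result of model theory. Points of $|G|$ behave like types in Ben Yaacov's theory of metric valued fields \cite{BY1,BY2}. Proposition~\ref{p:idem} is the analogue of Newelski's theorem on idempotent types \cite{New}, and its proof is an order property argument in the spirit of \cite{CGK}. The passage to an algebraic group over the residue field, and the transcendence degree argument in Proposition~\ref{p:conn}, are modelled on the work of Hrushovski and Rideau-Kikuchi \cite{HR} on stably dominated groups.
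\end{remark}

\begin{notation}
The ideal $\m$ is flat and idempotent. We write $\approx$ for a natural map that becomes an isomorphism after applying $\m\otimes_A-$. Groups are commutative. Unadorned $\Hom$ and $\Ext$ are taken in sheaves of abelian groups. We write $\Zp$ for $\underline{\Zp}$. As in \cite{LB}, all rings and index sets are bounded by a fixed inaccessible cardinal.
\end{notation}

\section{The category of locally compact sheaves}\label{s:lc}

\subsection{The arc topology and the $v$-topology}
Our $v$-sheaves do not depend on rings of integral elements, and it is convenient to forget these. From now on a \emph{sheaf} is a sheaf on perfectoid $R$-algebras for the arc topology \cite{S3}. Its covers are the finite families that are jointly surjective on Berkovich spectra. The sheaf represented by $B$ is written $\cM(B)$ and called \emph{affinoid}. Put $S=\cM(R)$; its Berkovich space is profinite.

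A $v$-cover is an arc cover. Conversely, an arc cover $B\to B'$ gives a $v$-cover of $\Spa(B,B^+)$ if one takes $B'^+$ minimal. So, for any choice of $R^+$, sheaves are the $v$-sheaves over $\Spa(R,R^+)$ whose value on $(B,B^+)$ is independent of $B^+$. This inclusion is exact and preserves cohomology and extension groups. By the valuative criterion \cite[Prop.~18.3]{S1}, the compact sheaves are exactly the quasi-compact quasi-separated sheaves for the arc topology.

A \emph{point} of a sheaf $Y$ is an element of $Y(L)$, where $L$ is a complete algebraically closed non-archimedean field over $R$. The set $|Y|$ consists of the points up to equality in a common extension. The image of a point in $|Y|$ is its \emph{class}. We use the following standard facts freely; compare \cite[\S\S12--13]{S1}.

\begin{lemma}\label{l:basic}
\begin{enumerate}
\item[(a)] A map of compact sheaves is surjective if and only if it is surjective on Berkovich spaces.
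\item[(b)] Compact subsheaves of a compact sheaf $Y$ correspond to closed subsets of $|Y|$. In particular, injectivity and equality of maps of compact sheaves can be tested on points.
\item[(c)] Compact sheaves are stable under limits, images, and quotients by compact equivalence relations. On compact sheaves, cofiltered limits commute with $|\cdot|$ and preserve surjections.
\item[(d)] Any product of surjections of sheaves is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
Limits of affinoids are affinoid. For affinoids, $|\cdot|$ commutes with cofiltered limits, and $|Z_1\times_ZZ_2|\to|Z_1|\times_{|Z|}|Z_2|$ is surjective. Hence the fibre product of any family of covers of an affinoid is a cover, which gives (d). A closed subset of $|\cM(B)|$ is the image of an affinoid, namely the spectrum of the bounded product of its residue fields. This gives (a) and (b) for affinoids. The rest follows by writing a compact sheaf as the quotient of an affinoid by a compact equivalence relation.
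\end{proof}

For $y\in|Y|$, we write $Y_y$ for the compact subsheaf corresponding to $\{y\}$. Topological words applied to subsheaves refer to their Berkovich spaces.

\subsection{The category $\LC$}
By Lemma~\ref{l:basic}, $\LC^c$ is an abelian category in which cofiltered limits are exact. If $Y$ is locally compact, then $|Y|$ is locally compact Hausdorff, and its compact subsets correspond to the compact subsheaves of $Y$. Local compactness is preserved by finite products, base change and passage to closed subsheaves.

Let $G\in\LC$ and let $H$ be a compact subgroup. The map $|G|\to|G/H|$ is proper and surjective. It follows that $G/H$ is locally compact, and that the image of a neighbourhood of $H$ is a neighbourhood of $0$.

Since $\Z$ is dense in $\Zp$, closed subgroups of $G$ are submodules, and homomorphisms between objects of $\LC$ are $\Zp$-linear. If $Y\subset G$ is compact and $V$ is a neighbourhood of $0$, then $p^n\Zp\cdot Y\subset V$ for large $n$, by compactness. In particular $pG\neq G$ if $G$ is compact and nonzero.

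\begin{example}\label{ex}
a) A partially proper locally spatial diamond is locally compact: use the canonical compactifications of its quasi-compact open subsets. By \cite[Prop.~II.3.5]{FS}, this applies to $R^0\tau_*\cF$ for $\cF\in\Coh_X^-$.

b) For a compact Hausdorff space $\Gamma$, the sheaf $\underline\Gamma$ is compact, being a quotient of a profinite set.

c) The sheaf $\cO^\circ=\cM(R\langle t^{1/p^\infty}\rangle)$ is compact. Hence so are $\bA$ and $\bA_n=\bA/(p^n,[\varpi]^n)$.
\end{example}

The sheaf $\bT$ does not depend on $\varpi$, and it is the increasing union of copies of the $\bA_n$. It is $p$-divisible, and $\bT[p^n]=W_n(\cO)/W_n(\cO^\circ)$ is $[\varpi]$-divisible. Put $P_n=A_\varphi\otimes_AA/(p^n,[\varpi]^n)$. This is a torsion module, and the Koszul resolution gives
\begin{equation}\label{e:koszul}
\mathrm R\cHom_{A_\varphi}(P_n,\bT)=\mathrm R\cHom_A(A/(p^n,[\varpi]^n),\bT)=\bA_n.
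\end{equation}

\section{Generic points of compact groups}\label{s:generic}

In this section $R=F$ is an algebraically closed field with residue field $k$. All valued fields contain $F$, and embeddings are isometric and $F$-linear. The residue field of $L$ is written $\tilde L$. An element $y\in|Y|$ is \emph{rational} if it is the class of an $F$-point, that is, if $Y_y=\cM(F)$.

\subsection{Independent points}
Since $F$ is algebraically closed, the tensor product norm on $K\otimes_FL$ is multiplicative for all complete extensions $K,L$ of $F$ \cite[Cor.~3.14]{Poi}. So $K\widehat\otimes_FL$ has no nontrivial idempotent, and its spectrum is connected \cite[Cor.~7.4.2]{Ber}. Consequently
\begin{equation}\label{e:conn}
|Y_y\times Y_y|\text{ is connected for every }y\in|Y|.
\end{equation}
Subfields $K_1,\dots,K_n$ of a valued field $\Omega$ are \emph{independent} if $K_1\otimes_F\dots\otimes_FK_n\to\Omega$ is isometric. By multiplicativity, any sequence of fields has embeddings with independent images in a common field.

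\begin{lemma}\label{l:tensor}
Let $Y,Y'$ be locally compact sheaves. Let $a\in Y(K)$ and $a'\in Y'(K')$ have classes $y$ and $y'$, where $K,K'\subset\Omega$ are independent. The class $y\otimes y'\in|Y\times Y'|$ of $(a,a')$ depends only on $y$ and $y'$. It is separately continuous in $y$ and in $y'$.
\end{lemma}

\begin{proof}
Suppose first that $Y=\cM(B)$ and $Y'=\cM(B')$. The class is then the tensor product of the seminorms $y$ and $y'$. Fix $a'$, an element $f\in B\otimes_FB'$, and $\alpha<1$. Write the image of $f$ in $B\otimes_FK'$ as $\sum f_i\otimes e_i$, with the $e_i$ $\alpha$-orthogonal over $F$. Then
\[ \alpha\max_i|f_i(y)||e_i|\leq|f(y\otimes y')|\leq\max_i|f_i(y)||e_i|. \]
So $y\mapsto|f(y\otimes y')|$ is a uniform limit of continuous functions.

In general we may assume that $Y$ and $Y'$ are compact, and choose affinoid covers $Z\to Y$ and $Z'\to Y'$. The class of $(a,a')$ is the image of $z\otimes z'$ for some lifts $z,z'$ of $y,y'$. Embed $Z'$ in a product $P$ of copies of $\cO^\circ$. If $z_1,z_2$ both lift $y$, consider the two continuous maps $|P|\to|Y\times P|$ sending $w$ to the image of $z_i\otimes w$. They agree on $P(F)$, which is dense in $|P|$. So they are equal. By symmetry, the image of $z\otimes z'$ in $|Y\times Y'|$ depends only on $y$ and $y'$. Separate continuity descends along the quotient maps $|Z|\to|Y|$ and $|Z'|\to|Y'|$.
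\end{proof}

The operation $\otimes$ is functorial, symmetric and associative. Points $a_1,\dots,a_n$ of classes $y_1,\dots,y_n$ are \emph{independent} if $(a_1,\dots,a_n)$ has class $y_1\otimes\dots\otimes y_n$.

Taking $Y'=\cM(L)$, we obtain a canonical lift $y_L\in|Y_L|$ of $y$. It satisfies $(y_L)_{L'}=y_{L'}$ for $L\subset L'$. A point $b\in Y(L')$ of class $y$ is \emph{independent of $L$} if its class in $|Y_L|$ is $y_L$. Such points exist for suitable $L'$, and they are independent of every $L$-point.

\begin{corollary}\label{c:order}
\begin{enumerate}
\item[(a)] If $y\otimes y$ lies on the diagonal, then $y$ is rational.
\item[(b)] Let $Y,Y'$ be compact, and let $u_i\in Y(\Omega)$ and $v_j\in Y'(\Omega)$ be two sequences of points. If $(u_i,v_j)$ has class $q$ for all $i<j$ and class $q'$ for all $i>j$, then $q=q'$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Two $L$-points of class $y$ are both equal to any point of class $y$ independent of $L$. So the surjection $Y_y\to\cM(F)$ is injective.

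(b) Let $u\in|Y_\Omega|$ and $v\in|Y'_\Omega|$ be the limits of the sequences along a non-principal ultrafilter. By Lemma~\ref{l:tensor} over $\Omega$, both iterated limits of $(u_i,v_j)$ in $|(Y\times Y')_\Omega|$ equal $u\otimes v$. Now project to $|Y\times Y'|$.
\end{proof}

\subsection{Idempotents and compact subgroups}
Let $G$ be a locally compact sheaf of groups. For $x,y\in|G|$, let $x*y$ be the image of $x\otimes y$ under addition, and let $\check x$ be the image of $x$ under $-1$. Then $(|G|,*)$ is a commutative monoid with a separately continuous law.

\emph{Its invertible elements are rational.} Indeed, if $x*y=0$, then every $L$-point of class $x$ equals $-b$, where $b$ is a point of class $y$ independent of $L$.

\begin{proposition}\label{p:idem}
Let $e\in|G|$ satisfy $e*e=e$. Then $\check e=e$, and $H_e=G_e+G_e$ is a compact subgroup containing $G_e$. If $g\in H_e(L)$ and $b$ is a point of class $e$ independent of $L$, then $g+b$ is also of class $e$ and independent of $L$.
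\end{proposition}

\begin{proof}
We first show that translation by any $a\in G_e(L)$ fixes $e_L\in|G_L|$. Choose embeddings $\lambda_1,\lambda_2,\ldots:L\to\Omega$ with independent images, and view them as $\Omega$-points of $\cM(L)$. Every nonempty sum of distinct terms $\lambda_i(a)$ has class $e$. Put $s_j=\lambda_1(a)+\dots+\lambda_j(a)$, and consider the class of $(\lambda_i,s_j)$ in $|\cM(L)\times G|=|G_L|$. For $i>j$ it is $e_L$. For $i<j$, the pair $(\lambda_i,s_j-\lambda_i(a))$ has class $e_L$, so $(\lambda_i,s_j)$ has class $a+e_L$. Corollary~\ref{c:order}(b) gives $a+e_L=e_L$.

Let $H=G_e-G_e$, a compact subsheaf. Whether $g\in G(L)$ fixes $e_L$ is unaffected by enlarging $L$. So every element of $H(L)$ fixes $e_L$. Conversely, if $g$ fixes $e_L$, then $g=(g+b)-b$ lies in $H$, for $b$ as in the statement. Thus $H(L)$ is the stabilizer of $e_L$, and $H$ is a subgroup containing $G_e$.

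In particular $\check e\in|H|$, so $\check e*e=e$. Applying $-1$ gives $e*\check e=\check e$. Hence $\check e=e$ and $H=H_e$.
\end{proof}

\begin{proposition}\label{p:bounded}
Let $\Sigma\subset|G|$ be a nonempty relatively compact subsemigroup. There are an idempotent $e$ and a compact subgroup $H\supset H_e$ such that $\Sigma\subset|H|$ and $H/H_e\simeq\underline\Gamma$ for a compact Hausdorff group $\Gamma$.
\end{proposition}

\begin{proof}
By separate continuity, the closure of $\Sigma$ is a semigroup, so we may assume that $\Sigma$ is compact. Let $\Sigma_0$ be a minimal nonempty closed ideal of $\Sigma$. For $x\in\Sigma$, the set $x*\Sigma_0$ is a closed ideal contained in $\Sigma_0$, hence equal to it. Therefore $\Sigma_0$ is a group, say with identity $e$, and for each $x\in\Sigma$ there is $y\in\Sigma_0$ with $x*y=e$.

The image $\Gamma$ of $\Sigma$ in $|G/H_e|$ is thus a compact set and a subgroup of the monoid $|G/H_e|$. So it consists of rational elements. The corresponding compact subsheaf $Q$ satisfies $Q(L)=\Gamma$ for all $L$. Hence $Q$ is a subgroup, and the natural map $Q\to\underline\Gamma$ is an isomorphism. In particular the law of $\Gamma$ is continuous. Take for $H$ the inverse image of $Q$.
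\end{proof}

\subsection{Residue fields}\label{ss:res}
For the rest of the section $F$ is maximal, and points have values in maximal fields. A finite-dimensional normed space over a maximal field has an orthonormal basis. This has the following consequences.
\begin{itemize}
\item The reduction of the normed algebra $L\otimes_FK$ is $\tilde L\otimes_k\tilde K$.
\item Subfields of $\Omega$ are independent if and only if their residue fields are linearly disjoint over $k$. As $k$ is algebraically closed, it is equivalent that these be algebraically independent over $k$.
\item If $L$ and $K$ are independent, the residue field of $LK$ is $\Frac(\tilde L\otimes_k\tilde K)$.
\end{itemize}

A compact sheaf need not be a diamond, so we must define the residue field of a class.

\begin{definition}
For $y\in|Y|$, let $\kappa(y)$ be the set of rules $f$ which assign to each $a\in Y(L)$ of class $y$ an element $f(a)\in\tilde L$, compatibly with all embeddings of maximal fields.
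\end{definition}

Any two points of class $y$ become equal in a common extension. So $\kappa(y)$ is a field containing $k$, and evaluation at $a$ identifies it with a subfield $\kappa(a)\subset\tilde L$.

\begin{lemma}\label{l:def}
Let $V$ be a $k$-vector space. Suppose given, for each $a\in Y(L)$ of class $y$, a subspace $I_a\subset\tilde L\otimes_kV$ whose formation commutes with extension of scalars along embeddings of maximal fields. Then $I_a$ is defined over $\kappa(a)$.
\end{lemma}

\begin{proof}
Fix a well-ordered basis of $V$. The reduced echelon basis of $I_a$ is unique, and is unchanged by extension of scalars. Its coefficients therefore define elements of $\kappa(y)$.
\end{proof}

We shall combine this with the following remark. Let $E,E'$ be extensions of $k$, and let $w\in\Frac(E\otimes_kE')$. Put
\[ I(w)=\{(u,v)\in(E\otimes_kE')^2:\ u=wv\}. \]
The formation of this $E$-subspace commutes with extension of $E$. It is defined over an intermediate field $k\subset E_0\subset E$ if and only if $w\in\Frac(E_0\otimes_kE')$. So there is a smallest such $E_0$, which we call the \emph{field of coefficients} of $w$. It is finitely generated over $k$, and does not change when $E$ is enlarged.

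\begin{proposition}\label{p:kappa}
\begin{enumerate}
\item[(a)] If $y$ is not rational, then $\kappa(y)\neq k$.
\item[(b)] If $a$ and $b$ are independent points, then $\kappa(a,b)=\kappa(a)\kappa(b)=\Frac(\kappa(a)\otimes_k\kappa(b))$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Fix $b\in Y(K)$ of class $y$. For $a\in Y(L)$ of class $y$, let $Z_a$ be the nonempty closed subset of $|\cM(L\widehat\otimes_FK)|$ on which $a=b$. On $L\otimes_FK$, let $\|\cdot\|$ be the tensor norm and let $\|\cdot\|_a\leq\|\cdot\|$ be the supremum over $Z_a$. The reductions of the elements $f$ with $\|f\|\leq1$ and $\|f\|_a<1$ form a proper ideal $I_a\subset\tilde L\otimes_k\tilde K$.

Let $L\subset L'$, and let $a'\in Y(L')$ be the image of $a$. Write $f\in L'\otimes_FK$ as $\sum e_if_i$, with $f_i\in L\otimes_FK$ and with the $e_i\in L'$ orthonormal over $L$. Then $\|f\|=\max\|f_i\|$. Also $\|f\|_{a'}=\max\|f_i\|_a$, because $Z_{a'}$ is the inverse image of $Z_a$ and so contains $z_{L'}$ for each $z\in Z_a$. Hence $I_{a'}=\tilde L'\otimes_{\tilde L}I_a$, and Lemma~\ref{l:def} applies.

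Suppose that $\kappa(y)=k$. Then $I_a$ comes from a proper ideal of the field $\tilde K$, so it is zero. By scaling, $\|\cdot\|_a=\|\cdot\|$. Given nonzero $f_1,\dots,f_n$, choose a point of $Z_a$ at which $|f_1\cdots f_n|$ equals $\|f_1\cdots f_n\|=\prod\|f_i\|$. At this point $|f_i|=\|f_i\|$ for all $i$. By compactness, $Z_a$ contains the point $\|\cdot\|$ itself. This means that $y\otimes y$ lies on the diagonal, so $y$ is rational.

(b) We may assume that $a$ and $b$ are defined over independent maximal subfields $L,K$ of $\Omega$. Let $w=f(a,b)\in\kappa(a,b)$, and let $E$ be the closure of $LK$. Its residue field $\tilde E=\Frac(\tilde L\otimes_k\tilde K)$ is perfect. We claim that $w\in\tilde E$.

If not, there are a lift $t\in\cO_\Omega$ of $w$ and an isometric $E$-embedding $E(t)\to\Omega$ that changes the reduction of $t$. Indeed, if $w$ is transcendental over $\tilde E$, take any lift and send it to $t+1$. If $w$ is algebraic, lift its minimal polynomial to $\cO_E$, take for $t$ the root lifting $w$, and send it to another root. Amalgamating two copies of $\Omega$ over $E(t)$, we get two $E$-embeddings of $\Omega$ in a maximal field. They agree on $(a,b)$ but not on $f(a,b)$, which is impossible.

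Now fix $b$ and $K$, and apply Lemma~\ref{l:def} to the spaces $I(f(a,b))$ as $a$ varies. We get $w\in\kappa(a)\tilde K$. Symmetrically, $w\in\tilde L\kappa(b)$. These two fields are linearly disjoint over $\kappa(a)\kappa(b)$, which is therefore their intersection.
\end{proof}

\subsection{Proof of Theorem~\ref{t:pw}}
Replacing $G$ by $G/pG\neq0$, we may assume that $pG=0$. Apply Proposition~\ref{p:bounded} to $\Sigma=|G|$. If $\Gamma\neq0$, classical Pontryagin duality gives a surjection $G\to\underline\Gamma\to\Fp$. So assume that $G=H_e$. Then $e$ is not rational, since $0$ is the only rational idempotent.

\medskip
\emph{Step 1: a birational group law over $k$.} Let $a,b,c$ be independent points of class $e$. By Proposition~\ref{p:kappa}, we can choose $f\in\kappa(e)\setminus k$, and $f(a+c)\in\kappa(a)\kappa(c)$. Let $\kappa_0\subset\kappa(e)$ be the subfield such that $\kappa_0(a)$ is the field of coefficients of $f(a+c)$ in $\kappa(a)$. It is finitely generated over $k$. It differs from $k$: otherwise, by symmetry, $f(a+c)$ would lie in $\kappa(c)\cap\kappa(a)=k$, and $f$ would lie in $k$.

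Consider $w=f(a+b+c)\in\Frac(\kappa(a,b)\otimes_k\kappa(c))$. As $a+b$ and $c$ are independent of class $e$, the field of coefficients of $w$ in $\kappa(a,b)$ is $\kappa_0(a+b)$. As $a$ and $b+c$ are independent of class $e$, we also have
\[ w\in\kappa_0(a)\kappa(b+c)\subset\kappa_0(a)\kappa(b)\kappa(c). \]
Hence $\kappa_0(a+b)\subset\kappa_0(a)\kappa(b)$. Exchanging $a$ and $b$ and intersecting, we obtain
\[ \kappa_0(a+b)\subset\kappa_0(a)\kappa_0(b). \]
This inclusion persists if we replace $\kappa_0$ by its compositum with its image under $-1$, and we do so. By Proposition~\ref{p:idem}, the points $a+b$ and $-b$ are independent of class $e$. So $\kappa_0(a)\subset\kappa_0(a+b)\kappa_0(b)$ as well.

Thus addition defines a commutative and associative rational law on a variety with function field $\kappa_0$, and $(a,b)\mapsto(a+b,b)$ is birational. By Weil's theorem \cite{We}, \cite[\S5.1]{BLR}, such a law is birational to that of a smooth connected algebraic group $J$ over $k$. Here $J$ is commutative and nonzero. Evaluation of $\kappa_0=k(J)$ gives natural maps $\rho:G_e(L)\to J(\tilde L)$, with values above the generic point of $J$, such that $\rho(a+b)=\rho(a)+\rho(b)$ for independent $a,b$.

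By Proposition~\ref{p:idem}, the points $a$ and $ja+b$ are independent of class $e$ for every integer $j$. Hence $\rho(b)=\rho(pa+b)=p\rho(a)+\rho(b)$, and so $pJ=0$. Tori and abelian varieties are $p$-divisible, so Chevalley's structure theorem shows that $J$ is unipotent. It therefore surjects onto the additive group. We obtain $h\in\kappa(e)\setminus k$ such that
\[ h(a+b)=h(a)+h(b)\quad\text{for independent $a,b$ of class $e$.} \]

\medskip
\emph{Step 2: lifting $h$.} Choose $a_0\in G_e(K)$, viewed as a surjection $q:Z=\cM(K)\to G_e$. Choose a lift $t\in\cO_K$ of $h(a_0)$, viewed as a map $Z\to\cO^\circ$. For every point $z$ of $Z$, the reduction of $t(z)$ is $h(qz)$.

Hence $|t(z)-t(z')|<1$ on the compact sheaf $Z\times_{G_e}Z$. Likewise $|t(z'')-t(z)-t(z')|<1$ on the compact sheaf of triples such that $(qz,qz')$ has class $e\otimes e$ and $qz''=qz+qz'$. By compactness, both functions are bounded by $|\pi|$ for some pseudo-uniformizer $\pi\in F$. So $t$ descends to a map $\bar t:G_e\to\cO^\circ/\pi$ that is additive on independent pairs.

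Let $a,a'\in G_e(L)$ be arbitrary, and let $c$ be of class $e$ and independent of $L$. Then $a'+c$ is also of class $e$ and independent of $L$, so
\[ \bar t(a)+\bar t(a')=\bar t(a+a'+c)-\bar t(c). \]
The left side therefore depends only on $a+a'$. It descends along the surjection $G_e\times G_e\to G$ to a map $\chi:G\to\cO^\circ/\pi$. For $g\in G(L)$ and any $c$ as above, we have $\chi(g)=\bar t(g+c)-\bar t(c)$. Computing $\chi(g)$ with $g'+c$ in place of $c$ shows that $\chi(g+g')=\chi(g)+\chi(g')$. Also $\chi=\bar t$ on $G_e$.

Finally, $h(a_0)$ is transcendental over $k$, so the class of $t$ in $|\cO^\circ|$ is the Gauss point. The inverse image of $\chi(G)$ in $\cO^\circ$ is a compact subgroup containing this class. After an extension of the field, every point of $\cO^\circ$ is a difference of two points of this class. So $\chi$ is surjective.\qed

\section{Extension groups with values in $\bT$}\label{s:ext}

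We return to a general base $R$. The goal of this section is the following result.

\begin{theorem}\label{t:ext}
Let $G\in\LC^c$. Then $\Ext^i(G,\bT)\approx0$ for $i>0$, and $\D(G)\neq0$ if $G\neq0$. Hence $\D$ is exact and reflects isomorphisms.
\end{theorem}

\subsection{Limits and base change}
Let $R\to R'$ be a map to another strictly totally disconnected base, and put $A'=W(R'^\circ)$. The map $R^\circ/\varpi\to R'^\circ/\varpi$ is flat \cite[Prop.~7.23]{S1}. By d\'evissage, $A'\otimes_A-$ is exact on torsion modules. It is also faithful on them if $R$ and $R'$ are fields.

A torsion $A$-module is a sheaf on the profinite set $|S|$. Its stalks are almost its base changes to the residue fields of $S$. So it is almost zero if its base change to every maximal field is almost zero.

Put $T=\varinjlim A/(p^n,[\varpi]^n)$, with transition maps given by $p[\varpi]$. The almost acyclicity of $\cO^\circ$ on affinoids \cite[Prop.~8.8]{S1} gives, by d\'evissage and passage to the colimit,
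\begin{equation}\label{e:aff}
\mathrm R\Gamma(\cM(B),\bT)\approx W(B^\circ)\otimes_AT.
\end{equation}

\begin{lemma}\label{l:cont}
Let $h^i$ denote either the functor $H^i(-,\bT)$ on compact sheaves, or the functor $\Ext^i(-,\bT)$ on compact groups. It takes values in torsion modules, and:
\begin{enumerate}
\item[(a)] $\varinjlim h^i(Y_\alpha)\approx h^i(\varprojlim Y_\alpha)$ for every cofiltered system;
\item[(b)] $A'\otimes_Ah^i(Y)\approx h^i(Y_{R'})$.
\end{enumerate}
Moreover $\Ext^i(G,-)$ commutes with filtered colimits if $G$ is compact.
\end{lemma}

\begin{proof}
The cohomology of a compact sheaf commutes with filtered colimits of coefficients. In particular $H^i(Y,\bT)=\varinjlim H^i(Y,\bA_n)$ is torsion. A group $G$ has a functorial resolution by finite sums of sheaves $\Z[G^n]$, by the theorem of Breen--Deligne \cite[Th.~4.5]{S2}. Its spectral sequence reduces the assertions on $\Ext^i$ to those on $H^i$. For affinoids, (a) and (b) follow from \eqref{e:aff}.

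For (a) in general, reindex the system by a directed set in which each element has finitely many predecessors. Choose inductively affinoid covers
\[ Z_\alpha\longrightarrow Y_\alpha\times_{\lim_{\beta<\alpha}Y_\beta}\lim_{\beta<\alpha}Z_\beta. \]
By induction, $\lim Z_\beta\to\lim Y_\beta$ is surjective over each finite downward closed set of indices. So each $Z_\alpha\to Y_\alpha$ is surjective, and so is their limit.

Let $Q(Y_\bullet)$ be the cone of $\varinjlim\mathrm R\Gamma(Y_\alpha,\bT)\to\mathrm R\Gamma(\varprojlim Y_\alpha,\bT)$, tensored with $\m$. It lies in degrees $\geq-1$. By descent, it is the totalization of the cones attached to the terms of the \v Cech nerve of $Z_\bullet\to Y_\bullet$. The first of these cones vanishes. So if $Q$ lies in degrees $\geq d$ for all systems, it lies in degrees $\geq d+1$ for all systems. Hence $Q=0$.

The same induction, applied to an affinoid cover of $Y$, proves (b).
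\end{proof}

\subsection{The cases $G=\Fp$, $\cO^\circ$ and $\bA_n$}

\begin{proposition}\label{p:breen}
There are natural almost isomorphisms
\begin{enumerate}
\item[(a)] $\RHom(\Fp,\bT)\approx R/R^\circ$ and $\RHom(\Zp,\bT)\approx T$;
\item[(b)] $\RHom(\cO^\circ,\bT)\approx\bigoplus_{j\in\Z}(R/R^\circ)\varphi^j$ and $\RHom(\bA,\bT)\approx\bigoplus_{j\in\Z}T\varphi^j$;
\item[(c)] $\RHom(\bA_n,\bT)\approx P_n$, induced by evaluation on $\bA_n=\Sol(P_n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $pG=0$, then $\RHom(G,\bT)=\RHom_{\Fp}(G,\cO/\cO^\circ)$, because $\bT$ is $p$-divisible. This gives the first half of (a).

The first half of (b) is the computation of \cite[\S3]{AL}, which we recall. An $\Fp$-vector space $V$ has a functorial resolution by finite sums of terms $\Fp[V^n]$ \cite{Mac}. Apply it to $V=\cO^\circ$. By acyclicity,
\[ \mathrm R\Gamma((\cO^\circ)^n,\cO/\cO^\circ)\approx(R/R^\circ)\otimes_{\Fp}\Fp[t_1^{1/p^\infty},\dots,t_n^{1/p^\infty}]. \]
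So the resulting complex is almost the tensor product of $R/R^\circ$ with the complex that computes $\RHom_{\Fp}(\Ga,\Ga)$ on the site of perfect $\Fp$-schemes. By Breen's theorem \cite{Br}, the latter is $\Fp[\varphi^{\pm1}]$ in degree $0$.

The second halves of (a) and (b) follow by d\'evissage modulo $p^n$ and Lemma~\ref{l:cont}(a).

For (c), note that $P_n$ is an iterated extension of copies of $P_1$. By \eqref{e:koszul} we may thus assume that $n=1$, so that $\bA_1=\cO^\circ/\varpi$. Precomposition with $\varpi$ multiplies the $j$-th summand in (b) by $\varpi^{p^j}$. This map is surjective, and its kernel is $\bigoplus_j(\varpi^{-p^j}R^\circ/R^\circ)\varphi^j=A_\varphi\cdot\varpi^{-1}\simeq P_1$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{t:ext}]
By Lemma~\ref{l:cont}(b), we may assume that $R$ is a maximal field. Proposition~\ref{p:breen} proves the theorem for $\Fp$ and for every $\cO^\circ/\pi$. Since $\D$ is left exact, Theorem~\ref{t:pw} gives $\D(G)\neq0$ for $G\neq0$.

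Define a decreasing transfinite chain of compact subgroups, starting with $G_0=G$. If $G_\alpha\neq0$, let $G_{\alpha+1}$ be the kernel of a surjection provided by Theorem~\ref{t:pw}. At a limit ordinal $\lambda$, take the intersection; then $G/G_\lambda=\varprojlim_{\alpha<\lambda}G/G_\alpha$. The chain reaches $0$, since the closed subsets of $|G|$ form a set.

Now $\Ext^i(G/G_\alpha,\bT)\approx0$ for all $i>0$, by induction on $\alpha$. Use the long exact sequence at successor ordinals, and Lemma~\ref{l:cont}(a) at limit ordinals.
\end{proof}

\section{Compact groups and Dieudonn\'e modules}\label{s:dual}

\begin{proposition}\label{p:sol}
Let $M$ be a torsion $A_\varphi$-module. Then $\mathrm R\cHom_{A_\varphi}(M,\bT)$ is concentrated in degree $0$, the sheaf $\Sol(M)$ belongs to $\LC^c$, and evaluation is an isomorphism $\m\otimes_AM\simeq\D(\Sol(M))$.
\end{proposition}

\begin{proof}
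Suppose first that $M=\bigoplus P_{n_i}$. By \eqref{e:koszul} and the exactness of products, the complex is $\prod\bA_{n_i}$. The last assertion then follows from Proposition~\ref{p:breen}(c) and Lemma~\ref{l:cont}(a).

In general, $M$ has a left resolution $M_\bullet$ by such direct sums. Then $\mathrm R\cHom_{A_\varphi}(M,\bT)$ is the complex $\Sol(M_\bullet)$, whose terms and cohomology sheaves lie in $\LC^c$. Since $\D$ is exact,
\[ \D\big(H^i(\Sol(M_\bullet))\big)=H_i(\m\otimes_AM_\bullet). \]
The right side is $\m\otimes_AM$ for $i=0$, and zero for $i>0$. By Theorem~\ref{t:ext}, $H^i(\Sol(M_\bullet))=0$ for $i>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(i)]
By the proposition, $\D\circ\Sol$ is isomorphic to the identity of $\DM$. For $G\in\LC^c$, let $\varepsilon:G\to\Sol(\D(G))$ be the evaluation map. Then $\D(\varepsilon)$ is a left inverse of the isomorphism $\D(G)\simeq\D(\Sol(\D(G)))$. So $\D(\varepsilon)$ is an isomorphism, and so is $\varepsilon$ by Theorem~\ref{t:ext}.

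Let $H\in\LC^c$ and $M=\D(H)$. By the proposition and adjunction,
\[ \RHom(G,H)=\RHom_{A_\varphi}(M,\RHom(G,\bT)). \]
The functor $\RHom_{A_\varphi}(M,-)$ is the fibre of $\varphi-1$ on $\RHom_A(M,-)$. It kills almost zero modules, because $M\otimes^L_AA/\m=0$. By Theorem~\ref{t:ext}, we may therefore replace $\RHom(G,\bT)$ by $\D(G)$.
\end{proof}

A \emph{character} of $G\in\LC^c$ will mean an element of $\m\cdot\Hom(G,\bT)$, that is, of the image of $\D(G)$.

\begin{corollary}\label{c:char}
Let $G\in\LC^c$. The common kernel of the characters of $G$ is zero. Every character of a compact subgroup extends to a character of $G$. Every character vanishes on a neighbourhood of $0$.
\end{corollary}

\begin{proof}
The first assertion holds because $G=\Sol(\D(G))$, and the second because $\D$ is exact. For the third, apply Lemma~\ref{l:cont}(a) to the compact neighbourhoods of the zero section.
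\end{proof}

\section{The category $\LC$ in terms of Dieudonn\'e modules}\label{s:loc}

The main point of Theorem~\ref{t:main}(ii) is the following.

\begin{theorem}\label{t:union}
Let $G\in\LC$. Every compact subsheaf of $G$ is contained in a compact subgroup.
\end{theorem}

The classical argument covers a compact set by finitely many translates of a neighbourhood of $0$. Such covers do not exist here, even for $\cO^\circ$. We use characters instead.

\subsection{Compact subgroups that are neighbourhoods}

\begin{lemma}\label{l:spread}
Let $G\in\LC$ and $s\in|S|$. Let $H\subset H_1$ be compact subgroups of the fibre $G_s$, and let $\chi$ be a character of $H_1/H$. There are a compact neighbourhood $W$ of $H_1$ in $G$ and a map $\psi:W\to\bT$ extending $\chi$ such that:
\begin{itemize}
\item $\psi$ vanishes on a neighbourhood of $H$ in $G$;
\item $\psi(a-b)=\psi(a)-\psi(b)$ whenever $a$, $b$ and $a-b$ lie in $W$.
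\end{itemize}
\end{lemma}

\begin{proof}
Write $\chi=c^2\chi'$ with $c\in\m$. The sheaf $H_1$ is the limit of its compact neighbourhoods $W$. By Lemma~\ref{l:cont}(a), $c\chi'$ extends to a map $\psi'$ on one of them.

The map $\psi'(a-b)-\psi'(a)+\psi'(b)$ is defined on the compact sheaf of pairs with $a,b,a-b\in W$. It vanishes on $H_1\times_SH_1$, which is the limit of these sheaves as $W$ shrinks. By the same lemma, its product with $c$ vanishes for small $W$. Likewise $c\psi'$ vanishes near $H$. Take $\psi=c\psi'$.
\end{proof}

The zero locus of $\psi$ is compact, since $\psi$ factors through some $\bA_n\subset\bT$.

\begin{proposition}\label{p:vd}
Suppose that $R=F$ is a field, and let $G\in\LC$. Every compact subgroup of $G$ has a neighbourhood which is a compact subgroup.
\end{proposition}

\begin{proof}
Passing to a quotient, it suffices to treat the subgroup $0$. Suppose that no neighbourhood of $0$ lies in a compact subgroup. Fix a compact neighbourhood $Y$ of $0$. The compact neighbourhoods $V_i$ of $0$ with $\Zp\cdot V_i\subset Y$ form a basis, indexed by a set $I$.

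By Proposition~\ref{p:bounded}, the semigroup generated by $|V_i|$ is not contained in $|Y|$. So, for some field $L_i$, finitely many elements of $V_i(L_i)$ generate a subgroup $\Delta_i\not\subset Y(L_i)$. Taking as few elements as possible, we have $\Delta_i\subset(Y+Y)(L_i)$. Enlarge $L_i$ so that all elements of $\Delta_i$ lift to a fixed affinoid cover of $Y+Y$.

Let $R'$ be the ring of bounded families in $\prod L_i$. It is strictly totally disconnected, and the Berkovich space of $S'=\cM(R')$ is the space of ultrafilters on $I$. Using the lifts, each $g=(g_i)\in\prod\Delta_i$ extends to a map $S'\to Y+Y$. The extension is unique because $I$ is dense, so it is additive in $g$.

Let $u$ be an ultrafilter along which $V_i$ tends to $0$, and let $L$ be the residue field of $S'$ at $u$. The points $g(u)$ form a subgroup of $G(L)$ contained in $Y+Y$. By Proposition~\ref{p:bounded} over $L$, they lie in a compact subgroup $H_1\subset G_L$.

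Let $\chi$ be a character of $H_1$. Apply Lemma~\ref{l:spread} to $G_{R'}$, with $s=u$ and $H=0$. For $u$-almost all $i$ we have $\Delta_i\subset W(L_i)$; otherwise some $g(u)$ would fail to be interior to $W$. For $u$-almost all $i$, the map $\psi$ also vanishes on $V_i\times\{i\}$, hence on the generators of $\Delta_i$, hence on $\Delta_i$. Passing to the limit gives $\chi(g(u))=0$ for all $g$.

By Corollary~\ref{c:char}, $g(u)=0$ for all $g$. But if we choose $g_i\notin Y(L_i)$ for all $i$, then $g(u)$ is not interior to $Y$. This is a contradiction.
\end{proof}

\subsection{Connected compact subsheaves}

\begin{proposition}\label{p:conn}
Suppose that $R=F$ is a maximal field. Let $G\in\LC$, and let $Y\subset G$ be a compact subsheaf containing $0$, with $|Y|$ connected. Then $Y$ is contained in a compact subgroup.
\end{proposition}

\begin{proof}
We may divide $G$ by any compact subgroup, and replace $Y$ by its image. Proposition~\ref{p:vd} gives a compact subgroup which is a neighbourhood of $0$, and it contains $p^nY$ for large $n$. Dividing by it and passing to the $p^n$-torsion, we may assume that $p^nG=0$.

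\medskip
\emph{Step 1: a uniform bound on transcendence degrees.} Choose again a compact subgroup $U$ which is a neighbourhood of $0$. By Corollary~\ref{c:char} and compactness, there are characters $\chi_1,\dots,\chi_r$ of $U$ whose common kernel $U_0$ is interior to $U$. They extend to every compact subgroup containing $U$. Divide $G$ by $U_0$. Then every compact subgroup $H$ admits a homomorphism
\[ \chi:H\longrightarrow\bT[p^n]^r=(W_n(\cO)/W_n(\cO^\circ))^r \]
whose kernel $Q$ has $0$ as an isolated point.

For $x\in|Q|$, the sheaf $Q_x-Q_x$ contains $0$ and is connected by \eqref{e:conn}. So it is zero, and $x$ is rational. By translation, $x$ is isolated. Thus $Q$ is a finite constant group.

Put $m=nr$ and let $a\in H(\Omega)$. After enlarging $\Omega$, lift $\chi(a)$ to $W_n(\Omega)^r$. Let $E\subset\Omega$ be the completed algebraic closure of the field generated over $F$ by the $m$ Witt coordinates. Then $\tilde E$ has transcendence degree at most $m$ over $k$.

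The fibre of $\chi$ over the resulting $E$-point is a compact sheaf over $E$. It has at most $\#Q$ points in any field. So among $\#Q+1$ of its points, of the same class and independent over $E$, two coincide. By Corollary~\ref{c:order}(a), all its points are rational over $E$. In particular $a\in H(E)$. The integer $m$ does not depend on $H$.

\medskip
\emph{Step 2: a relatively compact semigroup.} Let $\Sigma$ be the set of elements of $|Y|$ that lie in some compact subgroup. Let $x_1,\dots,x_l\in\Sigma$, and put $y=x_1*\dots*x_l$. Choose $a_j\in G(K_j)$ of class $x_j$, with $K_1,\dots,K_l$ independent in $\Omega$. The sum $a=\sum a_j$ has class $y$ and lies in a compact subgroup. So it is defined over a field $E$ as in Step~1.

As $j$ increases, the transcendence degree of $\tilde E\tilde K_1\cdots\tilde K_j$ over $\tilde K_1\cdots\tilde K_j$ drops at most $m$ times. Let $J$ be the set of indices at which it does not drop. For $j\in J$, the field $\tilde K_j$ is algebraically independent of $\tilde E\tilde K_1\cdots\tilde K_{j-1}$ over $k$. By \S\ref{ss:res}, the fields $E$ and $K_j$, for $j\in J$, are independent.

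Take classes in the equality $a-\sum_{j\in J}a_j=\sum_{j\notin J}a_j$. Writing $\prod$ for products in $(|G|,*)$, we get
\[ y*\prod_{j\in J}\check x_j=\prod_{j\notin J}x_j,\qquad\text{hence}\qquad\prod_{j=1}^l(x_j*\check x_j)=y*\check y=\prod_{j\notin J}(x_j*\check x_j). \]
The last product has at most $m$ factors. So the semigroup generated by the $x*\check x$, for $x\in\Sigma$, lies in the sum of $m$ copies of $Y-Y$. By Proposition~\ref{p:bounded}, it lies in a compact subgroup $N$. Every $x\in\Sigma$ becomes invertible, hence rational, in $|G/N|$.

\medskip
\emph{Step 3: conclusion.} Let $N'$ be a compact subgroup which is a neighbourhood of $N$. The set $|Y|\cap|N'|$ is nonempty, closed in $|Y|$, and contained in $\Sigma$. So each $x$ in this set maps to a rational element of $|N'/N|$.

The subgroup $N'/N$ is a neighbourhood of $0$ in $G/N$. By translation, it is a neighbourhood of each of its rational elements. Hence $N'$ is a neighbourhood of $x$, and $|Y|\cap|N'|$ is also open in $|Y|$. By connectedness, $Y\subset N'$.
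\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{t:union}]
Let $Y\subset G$ be compact. Suppose first that $R=F$ is a field. By Proposition~\ref{p:bounded}, it suffices to show that all sums of points of $Y$ lie in one compact subsheaf. This can be checked after extending $F$, so we may assume that $F$ is maximal.

Let $x\in|Y|$. By \eqref{e:conn} and Proposition~\ref{p:conn}, $G_x-G_x$ lies in a compact subgroup $N$. The image $\bar x$ of $x$ in $|G/N|$ is then rational, so $x$ lies in the inverse image of the compact subgroup $\Zp\bar x$. By Proposition~\ref{p:vd}, $x$ is interior to a compact subgroup. Finitely many such subgroups cover $|Y|$, and their sum contains $Y$.

For general $R$, it suffices to work over a clopen neighbourhood of each $s\in|S|$. In $G_s$, choose a compact subgroup $H\supset Y_s$, and a compact subgroup $H_1$ which is a neighbourhood of $H$. Choose finitely many characters of $H_1/H$ whose common kernel $H_0\subset H_1$ is interior to $H_1$ in $G_s$. Extend them by Lemma~\ref{l:spread} to a map $\psi:W\to\bT^r$.

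Let $V\subset W$ be a compact neighbourhood of $H_0$ in $G$ with $V_s\subset H_1$. Let $N\subset V$ be the zero locus of $\psi$. It is compact, and $N_s=H_0$. It is a neighbourhood of $H$ in $G$. So, after shrinking $S$ around $s$, it contains $Y$ and the zero section.

The fibre of the compact sheaf $N-N$ at $s$ is $H_0$, which is interior to $V$. After shrinking $S$ again, $N-N\subset V$. The additivity of $\psi$ then gives $N-N\subset N$. Thus $N$ is a compact subgroup containing $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(ii) and (iii)]
A map from a compact sheaf to a filtered union factors through one of its terms. So, by part (i), filtered unions $G=\bigcup H_i$ of objects of $\LC^c$ are anti-equivalent to the objects of $\mathrm{Pro}(\DM)$ with surjective transition maps. By Theorem~\ref{t:union}, every object of $\LC$ is such a union. It remains to determine when such a union is locally compact.

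This happens if and only if, for each $i$, there is $j\geq i$ such that $H_j$ is a neighbourhood of $H_i$ in $H_l$ for all $l\geq j$. The condition is clearly necessary. Conversely, choose $j$ for $i$, and then $j'$ for $j$. The interior of $|H_j|$ in $|H_{j'}|$ contains $|H_i|$. It is open in $|H_l|$ for all $l\geq j'$, hence open in $|G|$.

Divide by $H_i$, and note that $\ker(\D(H_l)\to\D(H_j))=\D(H_l/H_j)$. The condition above becomes that of Definition~\ref{d:dm}, in view of the following claim.

\emph{A compact subgroup $U$ of $H\in\LC^c$ is a neighbourhood of $0$ if and only if $\D(H/U)$ is contained in a finitely generated submodule of $\D(H)$.}

Let $M\subset\D(H)$ be generated by $\chi_1,\dots,\chi_r$. The common kernel of the $\chi_i$ is $U_0=\Sol(\D(H)/M)$. By Proposition~\ref{p:sol}, $\D(H/U_0)=\m M$. So $U_0\subset U$ if and only if $\D(H/U)\subset M$. By Corollary~\ref{c:char} and compactness, the subgroups $U_0$ form a basis of neighbourhoods of the zero section. This proves the claim, and with it (ii).

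Compatibility with base change follows from Lemma~\ref{l:cont}(b). The last assertion of (iii) follows because strictly totally disconnected spaces form a basis of the $v$-topology, and properness can be checked $v$-locally on the base.
\end{proof}

\section{Banach--Colmez spaces and the curve}\label{s:curve}

Let $R=C^\flat$, $\varpi=p^\flat$ and $\xi=p-[\varpi]$. Then $A=A_{\inf}$, and the additive group over $C$ is $\Ga=(\bA/\xi)[1/p]$.

\subsection{The generic fibre of a Dieudonn\'e module}
Let $\alpha,\beta$ be pseudo-uniformizers with $|\alpha|\leq|\beta|$, and put $I=[|\alpha|,|\beta|]$. Let $A_I$ be the $p$-adic completion of $A[[\alpha]/p,\,p/[\beta]]$. Then $B_I=A_I[1/p]$ is the ring of functions on an affinoid $\mathcal Y_I\subset\mathcal Y$. Let $\bB_I$ be the corresponding period sheaf \cite[\S8]{LB}.

\begin{definition}
The \emph{generic fibre} of a torsion $A_\varphi$-module $M$ is the $\varphi$-equivariant system of complexes
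\[ M_I=(M\otimes_A^LA_I)^\wedge[1/p][-2], \]
where $\wedge$ denotes derived $p$-adic completion.
\end{definition}

Almost zero modules have zero generic fibre, since $[\varpi]$ is invertible in $B_I$. The complex $T[-2]$ is the local cohomology of $A$ along $(p,[\varpi])$, and $[\varpi]$ is nilpotent in $A_I/p$. Hence $T_I=B_I$. In the same way, the construction turns $W(B^\circ)\otimes_AT$ into $\bB_I(B)$, and the sheaf $\bT$ into $\bB_I$.

\begin{lemma}\label{l:gen}
For $\Lambda\in\LC^c$, we have $\D(\Lambda)_I=\RHom(\Lambda[1/p],\bB_I)$.
\end{lemma}

\begin{proof}
The functor $\RHom(\Lambda,-)$ commutes with derived completion. By Lemma~\ref{l:cont}, it commutes with filtered colimits of uniformly bounded below complexes. In particular it commutes with inverting $p$ and with tensoring by flat modules. It then commutes with $-\otimes^L_AA_I/p$. Indeed $A_I/p$ is a module over the valuation ring $A/p$, and so has a finite flat resolution over $A$.

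Therefore $\RHom(\Lambda,\bB_I)=\RHom(\Lambda,\bT)_I$, which is $\D(\Lambda)_I$ by Theorem~\ref{t:ext}. Finally, $p$ is invertible on $\bB_I$.
\end{proof}

\subsection{The equivalence of Le Bras}
For $\cF\in D^b(\Coh_X)$, let $\cF_I$ be the perfect complex of $B_I$-modules obtained by pulling back to $\mathcal Y_I$. Restriction of sections is a map $R\tau_*\cF\to\cF_I\otimes^L_{B_I}\bB_I$. It induces a map
\begin{equation}\label{e:ev}
\cF_I^\vee\longrightarrow\RHom(R\tau_*\cF,\bB_I),
\end{equation}
compatible with $\varphi$ and with change of $I$. The following computation runs parallel to \cite[\S3]{AL}.

\begin{proposition}\label{p:ev}
The map \eqref{e:ev} is an isomorphism.
\end{proposition}

\begin{proof}
The thick subcategory generated by $\cO_X$ and $i_{\infty*}C$ contains all the $\cO_X(n)$, so it is $D^b(\Coh_X)$. It suffices to treat these two sheaves. For $\cO_X$, both sides are $B_I$, by Lemma~\ref{l:gen} and Proposition~\ref{p:breen}(a), and the map is the identity.

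Let $\cF=i_{\infty*}C$, so that $R\tau_*\cF=\Ga$. Lemma~\ref{l:gen} and Proposition~\ref{p:breen}(b) give
\[ \RHom(\bA,\bB_I)=\Big(\bigoplus_{j\in\Z}A_I\varphi^j\Big)^\wedge[1/p]. \]
The complex $\RHom(\Ga,\bB_I)$ is the fibre of the endomorphism that multiplies the $j$-th term by $\varphi^j(\xi)=p-[\varpi]^{p^j}$. Up to a unit of $A_I$, this element is $p$ for $j\gg0$ and $[\varpi]^{p^j}$ for $j\ll0$. So for some $j_0$ it divides $p$ whenever $|j|>j_0$, and these terms do not contribute to the fibre.

On the other hand, $\cF_I=\bigoplus_{|j|\leq j_0}B_I/\varphi^j(\xi)$, and restriction of sections is given by the maps $\varphi^j:\bA/\xi\to\bB_I/\varphi^j(\xi)$. Using the two-term resolutions defined by $\xi$ and by the $\varphi^j(\xi)$, we see that \eqref{e:ev} is the inclusion of the terms with $|j|\leq j_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:curve}]
For $\cF\in\Coh_X^-$, the complex $R\tau_*\cF$ is a sheaf $V$ in degree $0$ \cite[\S6.2]{LB}. It is locally compact by Example~\ref{ex}. By Proposition~\ref{p:vd}, some compact subgroup $\Lambda$ is a neighbourhood of $0$, and then $V=\Lambda[1/p]$. For any $\Lambda\in\LC^c$ with $\Lambda[1/p]=V$, Lemma~\ref{l:gen} and Proposition~\ref{p:ev} give $\D(\Lambda)_I=\cF_I^\vee$, compatibly with $\varphi$ and with change of $I$.
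\end{proof}

We recover the main theorem of \cite{LB}, for the $v$-topology, in the derived form of \cite{AL}.

\begin{corollary}
The functor $R\tau_*$ is fully faithful on $D^b(\Coh_X)$, and induces an equivalence $\Coh_X^-\simeq\BC$.
\end{corollary}

\begin{proof}
Let $I$ be a fundamental interval for $\varphi$, and let $J$ be one of its endpoints. The curve is obtained by gluing the two ends of $\mathcal Y_I$. So, for $\cG\in D^b(\Coh_X)$, the complex $R\tau_*\cG$ is the fibre of the difference of the two restriction maps $\cG_I\otimes^L\bB_I\to\cG_J\otimes^L\bB_J$. By Proposition~\ref{p:ev},
\[ \RHom(R\tau_*\cF,R\tau_*\cG)=\mathrm{fib}\big((\cF^\vee\otimes^L\cG)_I\to(\cF^\vee\otimes^L\cG)_J\big)=\RHom_X(\cF,\cG). \]
The image of $\Coh_X^-$ is therefore stable under kernels, cokernels and extensions. It contains $\Qp$ and $\Ga$, so it contains $\BC$. The opposite inclusion is the elementary first step in the proof of \cite[Th.~7.1]{LB}.
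\end{proof}

\begin{thebibliography}{ALM}

\bibitem[AL]{AL} J.~Ansch\"utz, A.-C.~Le Bras, \emph{A Fourier transform for Banach--Colmez spaces}, J. Eur. Math. Soc. 27 (2025), 3651--3712.

\bibitem[ALM]{ALM} J.~Ansch\"utz, A.-C.~Le Bras, L.~Mann, \emph{A $6$-functor formalism for solid quasi-coherent sheaves on the Fargues--Fontaine curve}, arXiv:2412.20968.

\bibitem[BY1]{BY1} I.~Ben Yaacov, \emph{Stability and stable groups in continuous logic}, J. Symbolic Logic 75 (2010).

\bibitem[BY2]{BY2} I.~Ben Yaacov, \emph{Model theoretic properties of metric valued fields}, J. Symbolic Logic 79 (2014).

\bibitem[Ber]{Ber} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[BLR]{BLR} S.~Bosch, W.~L\"utkebohmert, M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[Br]{Br} L.~Breen, \emph{Extensions du groupe additif sur le site parfait}, in Surfaces alg\'ebriques, Lecture Notes in Math. 868, Springer, 1981.

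\bibitem[CGK]{CGK} A.~Chernikov, K.~Gannon, K.~Krupi\'nski, \emph{Definable convolution and idempotent Keisler measures III}, arXiv:2406.00912.

\bibitem[Col]{Col} P.~Colmez, \emph{Espaces de Banach de dimension finie}, J. Inst. Math. Jussieu 1 (2002).

\bibitem[CN]{CN} P.~Colmez, W.~Nizio\l, \emph{Topological Vector Spaces}, arXiv:2509.25981.

\bibitem[Fa]{Fa} L.~Fargues, \emph{Groupes analytiques rigides $p$-divisibles}, Math. Ann. 374 (2019).

\bibitem[FF]{FF} L.~Fargues, J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).

\bibitem[FS]{FS} L.~Fargues, P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Ge]{Ge} L.~Gerth, \emph{A Dieudonn\'e theory for analytic $p$-divisible groups and applications to Shimura varieties}, arXiv:2602.05764.

\bibitem[HR]{HR} E.~Hrushovski, S.~Rideau-Kikuchi, \emph{Valued fields, metastable groups}, Selecta Math. 25 (2019); corrected version, arXiv:1709.08801.

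\bibitem[LB]{LB} A.-C.~Le Bras, \emph{Espaces de Banach--Colmez et faisceaux coh\'erents sur la courbe de Fargues--Fontaine}, Duke Math. J. 167 (2018), 3455--3532; numbering as in arXiv:1801.00422.

\bibitem[Mac]{Mac} S.~Mac Lane, \emph{Homologie des anneaux et des modules}, Colloque de topologie alg\'ebrique, Louvain, 1956.

\bibitem[Man]{Man} L.~Mann, \emph{A $p$-adic $6$-functor formalism in rigid-analytic geometry}, arXiv:2206.02022.

\bibitem[Mat]{Mat} A.~Mathew, \emph{The mod $p$ Riemann--Hilbert correspondence and the perfect site}, arXiv:2205.11657.

\bibitem[New]{New} L.~Newelski, \emph{On type definable subgroups of a stable group}, Notre Dame J. Formal Logic 32 (1991).

\bibitem[Poi]{Poi} J.~Poineau, \emph{Les espaces de Berkovich sont ang\'eliques}, Bull. Soc. Math. France 141 (2013).

\bibitem[S1]{S1} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[S2]{S2} P.~Scholze, \emph{Lectures on condensed mathematics}, Bonn, 2019.

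\bibitem[S3]{S3} P.~Scholze, \emph{Berkovich motives}, arXiv:2412.03382.

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Groupes proalg\'ebriques}, Publ. Math. IH\'ES 7 (1960).

\bibitem[We]{We} A.~Weil, \emph{On algebraic groups of transformations}, Amer. J. Math. 77 (1955).

\end{thebibliography}

\end{document}
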